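\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\FF}{{\mathcal S}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[A Liouville theorem for steady water waves]{A Liouville theorem for steady water waves and the shape of the highest crests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1977 Longuet-Higgins and Fox computed a flow that rounds off the Stokes corner, and proposed it as the shape of a crest close to stagnation. We prove that, up to scaling and translation, it is the only smooth steady irrotational gravity flow of infinite depth with an unbounded free surface. No symmetry, monotonicity, graph property or growth condition is assumed. As a consequence, every steady wave, periodic or not and of any depth, is close to this flow or to the Stokes corner near each surface point where the speed is small. The estimate holds in a neighbourhood of universal size and is uniform over the whole Benjamin and Lighthill region. The proof rests on a monotonicity property of the flow force function.
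\end{abstract}

\maketitle

\section{Introduction}\label{s:introduction}

This paper is about two-dimensional steady gravity waves in irrotational flow, with no restriction on their amplitude or form. Benjamin and Lighthill \cite{BL} proposed to organise all such motions by two constants, the Bernoulli constant $r$ and the flow force $\FF$. They conjectured that $(r,\FF)$ always lies in a cusped region bounded by the uniform streams. Benjamin \cite{Benjamin} proved this for Stokes waves, and the later work on arbitrary waves is reviewed in \cite{Lok1}. Waves occupy only a part of that region: Lokharu found the barrier $\FF>\frac12r^2$ \cite{Lok1}, and then showed that all waves have small amplitude when $r$ is large \cite{Lok2}. The mechanism expected to limit the region is stagnation, when the fluid at a crest comes to rest. It is also among steep waves that computations reveal unequal crests \cite{CS} and asymmetry \cite{Zufiria}. A theory of all steady waves therefore needs a description of nearly stagnant crests that assumes nothing about the rest of the wave.

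Exact stagnation is well understood. The conjecture of Stokes, that the surface has a corner of $120^\circ$, was proved for symmetric monotone waves by Amick, Fraenkel and Toland \cite{AFT} and by Plotnikov \cite{Plotnikov}. V\u{a}rv\u{a}ruc\u{a} and Weiss \cite{VW} removed the structural assumptions; see also \cite{DYZ}. These theorems concern one solution at one singular point, and they do not describe smooth waves that are nearly singular.

For such waves Longuet-Higgins and Fox \cite{LHF} computed a smooth symmetric flow of infinite depth that approaches the Stokes corner far from its crest. McLeod \cite{McLeod} obtained flows of this kind as subsequential limits of magnified Stokes waves, and used them to prove that steep Stokes waves are inclined at more than $30^\circ$. Recently Li and Yang \cite{LY} proved that the limit is unique for symmetric monotone periodic waves on deep water. They compare these waves with the extreme wave, using its convexity and a computer-assisted proof of its uniqueness. For a general wave it was not known, as far as we are aware, whether the magnified crest is symmetric, or even whether it is a single crest rather than a cluster.

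Here we settle these questions by a Liouville theorem. A steady flow of infinite depth is either a bounded wave with uniform velocity at great depth, or the Stokes corner, or the Longuet-Higgins--Fox flow, and the last is unique. It follows that all nearly stagnant crests of all steady waves have the same shape. For the free boundary problem without gravity, entire solutions were classified in \cite{KLT,Traizet}, and the corresponding local structure theorem is due to Jerison and Kamburov \cite{JK}. There the model solution is explicit, whereas no formula is known for ours.

The proof has two parts. The monotonicity formula of \cite{VW} shows that an unbounded flow is asymptotic to the corner, but it gives no rate. This is not enough for the usual method of moving planes (see \cite{Serrin}, and \cite{CrS} for solitary waves), because the function to be controlled may grow at infinity. To overcome this we use the flow force function, which is the main tool in \cite{Basu,KLW,Lok1}. Our observation is that the difference of the flow force functions of two flows is strictly monotone along the curves on which their streamlines have equal heights, as long as their mean inclination keeps its sign. This gives a maximum principle at infinity that requires no decay, and it also gives uniqueness.

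\section{Statement of the problem}\label{s:statement}

We scale gravity to $1$ and measure heights from the level at which the fluid would be at rest. In a fluid domain $D\subset\{y<0\}$ with free surface $\Gamma$, the stream function satisfies
\begin{subequations}\label{sys}
\begin{alignat}{2}
\Delta\psi=0,\quad\psi&<0&\qquad&\text{in }D,\\
\tfrac12|\nabla\psi|^2+y&=0&&\text{on }\Gamma,\\
\psi&=0&&\text{on }\Gamma.
\end{alignat}
\end{subequations}
A \emph{classical solution of infinite depth} is one for which $\partial D=\Gamma$ is a simple curve going to infinity in both directions, and $\Gamma$ and $\psi$ are locally of class $C^{2,\gamma}$, the latter up to $\Gamma$. Nothing is assumed about their behaviour at infinity. For a \emph{classical solution of finite depth} we have $D=\{-r<y<\eta(x)\}$, the functions $\psi$ and $\eta$ have finite $C^{2,\gamma}$ norms, and $\psi=-m$ on the bottom $y=-r$. Here $m$ is the mass flux and $r$ is the Bernoulli constant. The setting of \cite{Benjamin,Lok1} is $m=1$.

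To include waves with corners, we take the complex potential $f=s+it$, where $t=\psi$, as the independent variable. The unknown is then $z(f)=x+iy$. Put $\Pi_m=\{-m<t<0\}$ and $\Pi=\Pi_\infty$, and write the complex velocity as
\[
w=1/z'=qe^{-i\theta}.
\]
Thus $q$ is the speed and $\theta$ is the inclination of the streamlines.

\begin{definition}\label{def}
A \emph{flow} with flux $m\in(0,\infty]$ is a function $z$, continuous on $\overline{\Pi_m}$ and holomorphic and injective in $\Pi_m$, with the following properties.
\begin{itemize}
\item[(a)] $q^2\le-2y$ in $\Pi_m$.
\item[(b)] Near every real point at which $y<0$, the function $z$ is $C^1$ up to the real axis and satisfies $-2y|z'|^2=1$ on it.
\item[(c)] If $m<\infty$, then $y>-r$ in $\Pi_m$ and $y=-r$ for $t=-m$.
\end{itemize}
A real point at which $y=0$ is a \emph{stagnation point}, and we set $q=0$ there.
\end{definition}

Condition (a) says that the pressure is non-negative. It holds automatically for classical solutions, each of which defines a flow (Lemma~\ref{l:classical}). To every flow we attach a reference speed $c\in(0,\infty]$ by
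\[
c=\frac mr\quad\text{if }m<\infty,\qquad\qquad
\frac1c=\lim_{t\to-\infty}\frac{y(it)}{t}\quad\text{if }m=\infty.
\]
The limit exists because $-y$ is a positive harmonic function. For $\lambda>0$ and real $s_0$, the rescaling
\begin{equation}\label{scaling}
z(f)\ \longmapsto\ \lambda^{-2}\bigl(z(s_0+\lambda^3f)-x(s_0)\bigr)
\end{equation}
takes flows to flows. It divides $q$ and $c$ by $\lambda$, and $m$ by $\lambda^3$. The Stokes corner is the flow
\[
z_0(f)=-i\bigl(\tfrac32if\bigr)^{2/3},\qquad w_0(f)=\bigl(\tfrac32if\bigr)^{1/3}.
\]
We can now state the classification.

\begin{theorem}\label{thm:main}
There is a flow $z_1$ of infinite depth, without stagnation points, for which the following is true. Put $z_a(f)=a^2z_1(f/a^3)$ for $a>0$. Then every flow of infinite depth is of exactly one of two types.
\begin{itemize}
\item[(i)] $c<\infty$. The free surface lies in the strip $-Cc^2\le y\le0$, where $C$ is an absolute constant, and $w\to c$ uniformly as $y\to-\infty$.
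\item[(ii)] $c=\infty$, and $z(f)=z_a(f-s_0)+x_0$ for some $a\ge0$ and $s_0,x_0\in\R$.
\end{itemize}
The flow $z_1$ satisfies $z_1(-\bar f)=-\overline{z_1(f)}$ and
\[
q(0)=1,\qquad\theta_s(0)<0,\qquad-\tfrac\pi2<\theta<0\ \text{ for }s>0,\ t\le0.
\]
Moreover $z_1/z_0\to1$ and $w_1/w_0\to1$ as $f\to\infty$ in $\overline\Pi$, where $w_a=1/z_a'$.
\end{theorem}

We call $z_1$ the Longuet-Higgins--Fox flow. Up to scaling and translation, it is the only classical solution of infinite depth with a free surface that is unbounded below. Our second theorem concerns arbitrary waves of finite or infinite depth.

\begin{theorem}\label{thm:crest}
There is an absolute constant $C$, and for every $\varepsilon>0$ there is $\delta>0$, such that every flow with $c<\infty$ has the following properties.
\begin{itemize}
\item[(i)] Let $s_*\in\R$ be a stagnation point or a point where $y_s=0$, and suppose that $a=q(s_*)\le\delta c$. Then
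\begin{equation}\label{close}
\left|\frac{w(s_*+f)}{w_a(f)}-1\right|\le\varepsilon
\qquad\text{for }f\in\overline\Pi,\quad0<|f|\le\delta c^3,
\end{equation}
and $s\,y_s(s_*+s)<0$ for real $s$ with $0<|s|\le\delta c^3$.
\item[(ii)] Every $s_0\in\R$ with $q(s_0)\le\delta c$ lies within distance $Cq(s_0)^3$ of such a point $s_*$.
\end{itemize}
\end{theorem}

Let us read this in the variables of Benjamin and Lighthill. There $m=1$ and $c=1/r$, which is comparable to the speed of the subcritical stream. At every point $(r,\FF)$ of their region, and for every wave, a surface speed below $\delta/r$ occurs only near a crest of the form \eqref{close}. The estimate covers a part of the fluid whose size is a fixed multiple of $r^{-2}$, however small $a$ is. In particular, troughs are never nearly stagnant, and nearly stagnant crests cannot cluster. The case $a=0$ is the Stokes conjecture, here in a form that is uniform over all waves.

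For $a>0$, the greatest inclination of the surface in the neighbourhood \eqref{close} is arbitrarily close to that of $z_1$ when $\varepsilon$ and $\delta$ are small. The computations in \cite{LHF} give $30.37^\circ$ for this angle. We do not classify the bounded waves, nor do we determine the exact region that they occupy in the $(r,\FF)$-plane.

\section{Proof of Theorem \ref{thm:main}}\label{s:proof}

We write $P$ for the Poisson integral in $\Pi$. By a theorem of Lewy \cite{Lewy}, condition (b) implies that $z$ continues analytically across the real axis near every point where $y<0$. We shall often use the relations
\begin{equation}\label{rel}
y_s=\frac{\sin\theta}q,\qquad y_t=\frac{\cos\theta}q,\qquad
(\log q)_s=-\theta_t,\qquad(\log q)_t=\theta_s.
\end{equation}

\subsection{Basic estimates}\label{s:basic}

\begin{lemma}\label{l:classical}
Every classical solution of \eqref{sys} defines a flow without stagnation points.
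\end{lemma}

\begin{proof}
By the Hopf lemma $\nabla\psi\ne0$ on $\Gamma$, so $y<0$ there. In the case of infinite depth, map $\Pi$ conformally onto the Jordan domain $D$ so that $\infty$ is fixed. By Kellogg's theorem the map $z$ is $C^1$ up to the real axis. The harmonic function $\psi\circ z$ is negative and vanishes on the axis. Hence it is a multiple of $t$, and it equals $t$ after a dilation. This gives (b).

The function $U=\log(q^2/(-2y))$ is subharmonic and vanishes on the axis. The Koebe distortion theorem and the Harnack inequality give, with some $\kappa>0$,
\[
|z'|\ge\kappa|t|\,|f-i|^{-4},\qquad-y\ge\kappa|t|\,|f-i|^{-2}.
\]
Therefore $U(Re^{-i\alpha})\le C\log(R/\sin\alpha)$ for large $R$. Seen from a fixed point, the harmonic measure of a half-disc of radius $R$ has density $O(R^{-1}\sin\alpha)$ with respect to $d\alpha$ on the arc. Letting $R\to\infty$, we obtain $U\le0$, which is (a).

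In the case of finite depth, map a strip conformally onto $D$, with top going to top and bottom to bottom. Then $\psi\circ z$ is bounded, harmonic and constant on each side, hence linear in $t$. This gives (b) and (c). The pressure $p=-y-\frac12q^2$ is bounded and superharmonic, with $p=0$ on $\Gamma$ and $p_y=-1$ on the bottom. Its even extension across the bottom is still superharmonic, and so $p\ge0$.
\end{proof}

Consider any flow. On the real axis $q^2=-2y$, and \eqref{rel} gives
\begin{equation}\label{cube}
(q^3)_s=-3\sin\theta\quad\text{wherever }q>0.
\end{equation}
Since $q$ is continuous on the axis, it follows that for all real $s$ and $s'$
\begin{equation}\label{lip}
|q^3(s)-q^3(s')|\le3|s-s'|,\qquad|y(s)-y(s')|\le\tfrac12|3(s-s')|^{2/3}.
\end{equation}
If $m=\infty$, the Herglotz representation of $-y$ reads
\begin{equation}\label{herglotz}
-y=|t|/c+P[\tfrac12q^2].
\end{equation}
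If $m<\infty$, the same formula holds with $\le$ in place of equality, by the maximum principle. In both cases \eqref{lip} yields
\begin{equation}\label{growth}
0<-y(f)\le|t|/c+C\bigl(q(0)^2+|f|^{2/3}\bigr)\quad\text{in }\Pi_m.
\end{equation}
We also have
\begin{equation}\label{cm}
c^3\le Cm\quad\text{if }m<\infty.
\end{equation}
Indeed, on the middle line of the strip $|z'|=|\nabla y|\le Cr/m=C/c$, while $q^2\le2r=2m/c$ by (a). The constants in \eqref{growth} and \eqref{cm} are absolute.

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
For $m=\infty$, \eqref{lip} and \eqref{herglotz} give $|z'-1/c|\le C|t|^{-1/3}$. Hence
\begin{equation}\label{holder}
|z(f)-z(f')-(f-f')/c|\le C|f-f'|^{2/3}\quad\text{in }\overline\Pi,
\end{equation}
with an absolute constant. Take a real point at which $q>0$, and rescale so that it becomes the origin and $q(0)=1$. Then $q^3\ge\frac12$ on $[0,\frac16]$, so $|z(\frac16)-z(0)|\le1$. Now \eqref{holder} shows that $1/c\le C$. In the original variables this means that $q\le Cc$ on the whole real axis. If $c<\infty$, then \eqref{herglotz} gives $|y-t/c|\le Cc^2$, and therefore $|z'-1/c|\le Cc^2/|t|$.
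\end{proof}

\subsection{Compactness}

\begin{lemma}\label{l:compact}
Let $z^n$ be flows with $m_n\to\infty$ and $c_n\to\infty$ (infinite values are allowed), and suppose that $z^n(0)$ is bounded. Then a subsequence converges, locally uniformly in $\overline\Pi$, to a flow with $m=c=\infty$. All derivatives converge uniformly near every point of $\overline\Pi$ at which the limit has $y<0$.
\end{lemma}

\begin{proof}
By \eqref{growth} and \eqref{lip}, the harmonic functions $y^n$ are locally bounded and have uniformly $C^{2/3}$ boundary values. Hence the $z^n$ are uniformly $C^{2/3}$ on bounded sets, and a subsequence converges to some $z$. By (a) we have $z'\ne0$. Thus $z$ is injective by Hurwitz's theorem, and it satisfies (a). Also $y=O(|f|^{2/3})$ at infinity by \eqref{growth}, so $c=\infty$.

Take a small half-disc centred at a real point where $y<0$. The harmonic functions $\tau^n=\log q^n$ are bounded above there by (a). They are uniformly bounded and Lipschitz on the diameter, and they converge at interior points. Let $h^n$ be the harmonic function equal to $\tau^n$ on the diameter and to the common upper bound on the arc. Then $h^n-\tau^n$ is non-negative, vanishes on the diameter, and is bounded at an interior point. By the boundary Harnack inequality and reflection, it is bounded with all its derivatives in a smaller half-disc.

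Hence $\tau^n$ and its conjugate function, and therefore $(z^n)'$, are bounded in $C^{1/2}$ near the point. The boundary condition $\tau^n=\frac12\log(-2y^n)$ and the Schauder estimates now give bounds for all derivatives. In particular, the limit satisfies (b).
\end{proof}

\subsection{Behaviour at infinity}

In the rest of this section all flows have $m=c=\infty$, unless stated otherwise.

\begin{lemma}\label{l:corner}
As $f\to\infty$ in $\overline\Pi$,
\begin{equation}\label{asym}
z/z_0\to1,\qquad w/w_0\to1,\qquad fw'/w\to\tfrac13.
\end{equation}
If $z$ has a stagnation point, then it is a translate of $z_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the stream function.} Put $D=z(\Pi)$, and let $B_\rho$ be the disc of radius $\rho$ about $z=0$. By (a) and injectivity, the set $E_\rho=\{f\in\Pi:|z|<\rho\}$ has finite area, equal to $\int_{D\cap B_\rho}q^2\,dx\,dy$. By \eqref{holder}, the set $E_{2\rho}$ contains the part in $\Pi$ of a disc of fixed radius about each point of $E_\rho$. So $E_\rho$ is bounded, that is, $z\to\infty$ as $f\to\infty$.

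Consequently $\psi=t\circ z^{-1}$ tends to zero at $\partial D$, and we extend it by zero outside $D$. By (a), the extension is locally Lipschitz, with $|\nabla\psi|^2\le2|y|$ and $|\psi|\le|y|^{3/2}$.

\emph{Step 2: the monotonicity formula of \cite{VW}.} With $X=(x,y)$, consider the vector fields
\[
\psi\nabla\psi\qquad\text{and}\qquad
\bigl(|\nabla\psi|^2-2y\bigr)X-2(X\cdot\nabla\psi)\nabla\psi.
\]
In $D$ their divergences are $|\nabla\psi|^2$ and $-6y$. By (b), both fields have zero normal component on the part of the surface where $y<0$. Multiply them by a radial cut-off and by a cut-off that vanishes for $y>-\epsilon$, and apply the divergence theorem in the $f$-plane, where the supports are compact. The second cut-off produces an error $O(\epsilon)$, because the fields are $O(|y|)$ on bounded sets. We find, for almost every $\rho$,
\[
\int_{D\cap B_\rho}|\nabla\psi|^2=\int_{\partial B_\rho}\psi\psi_\rho,\qquad
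-6\int_{D\cap B_\rho}y=\rho\int_{D\cap\partial B_\rho}\bigl(|\nabla\psi|^2-2y-2\psi_\rho^2\bigr).
\]
It follows that the bounded, locally absolutely continuous function
\[
M(\rho)=\rho^{-3}\int_{D\cap B_\rho}\bigl(|\nabla\psi|^2-2y\bigr)-\tfrac32\rho^{-4}\int_{\partial B_\rho}\psi^2
\]
satisfies
\begin{equation}\label{weiss}
M'(\rho)=2\rho^{-3}\int_{\partial B_\rho}\Bigl(\psi_\rho-\frac{3\psi}{2\rho}\Bigr)^2.
\end{equation}

\emph{Step 3: scaling limits.} Put $z^R(f)=R^{-2/3}z(Rf)$, and let $\psi^R$ be the corresponding stream function. We let $R\to\infty$; if $z(0)=0$, we also allow $R\to0$. Every sequence of such $R$ has a subsequence along which $z^R\to z_*$ as in Lemma~\ref{l:compact}, and $\psi^R\to\psi_*$ locally uniformly, with weakly convergent gradients. Here $z_*(0)=0$ and $\psi_*(z_*(f))=t$.

Since $M$ is bounded, \eqref{weiss} shows that $\psi_*$ is homogeneous of degree $\frac32$. It is harmonic where it is negative, and it vanishes for $y\ge0$. So the component of $\{\psi_*<0\}$ containing $z_*(\Pi)$ is a sector of angle $2\pi/3$, in which $\psi_*=\im(Kz^{3/2})$ for some constant $K$. Hence $Kz_*^{3/2}=f$, that is, $z_*=\kappa z_0$ with $\kappa\in\mathbb C\setminus\{0\}$.

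By (a) we have $y_*(\pm1)<0$, so (b) applies at both points. Since $|z_*'(1)|=|z_*'(-1)|$, it gives $y_*(1)=y_*(-1)$. Thus $\kappa$ is real, and then (b) gives $\kappa^3=1$. We conclude that the whole family $z^R$ converges to $z_0$, with all derivatives on $\overline\Pi\cap\{\frac12\le|f|\le2\}$. This proves \eqref{asym}. It also proves the same relations as $f\to0$ when $z(0)=0$.

\emph{Step 4: stagnation.} Suppose that there is a stagnation point. After translations, $z(0)=0$. By Step 3 and Rouch\'e's theorem, the image of any neighbourhood of a zero of $z$ contains $-i\epsilon$ for all small $\epsilon>0$. Since $z$ is injective in $\Pi$, it has no other zero. Together with Step 3, this shows that $|z/z_0|$ is bounded away from zero.

Thus the sets $\{|z^R|<1\}$ are uniformly bounded. As $R\to0$ or $R\to\infty$, their areas converge to that of $\{|z_0|<1\}$, and their images converge in measure to the part of the Stokes sector in $B_1$. Also $\psi^R$ converges uniformly on $\partial B_1$ to the stream function of $z_0$. Hence $M(0+)=M(\infty)$. By \eqref{weiss}, $\psi$ is homogeneous, and the argument of Step 3 gives $z=z_0$.
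\end{proof}

From now on we consider flows without stagnation points. They are analytic in a neighbourhood of $\overline\Pi$. We choose the branch of $\theta$ that is asymptotic to $-\frac13\arg(if)$, and we claim that
\begin{equation}\label{graph}
|\theta|<\tfrac\pi2\quad\text{in }\overline\Pi.
\end{equation}
Here we use the classical argument with the pressure (compare \cite{Spielvogel}). The function $p=-y-\frac12q^2$ is non-negative, superharmonic and not identically zero, and it vanishes on the real axis. So $p_t<0$ there, which by \eqref{rel} means that
\[
q^3\theta_s>-\cos\theta.
\]
As $s$ increases, $\theta$ can therefore meet the levels $\pm\pi/2$ only by crossing them upwards. Since $\theta\to\mp\pi/6$ as $s\to\pm\infty$, it meets neither. The maximum principle for the bounded harmonic function $\theta$ now gives \eqref{graph}.

\subsection{The flow force function and nodal lines}\label{s:flowforce}

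Let $G=\im\int w\,df$. On the real axis $G_s=-q\sin\theta=2yy_s$, so we can fix the constant of integration by requiring that
\[
G=y^2\quad\text{for }t=0.
\]
Writing $w=u-iv$, we see that $F=\frac12(G-y^2)$ satisfies $dF=(p+u^2)\,dy-uv\,dx$. Thus $F$ is the flow force function of \cite{Basu,Lok1}, normalised to vanish on the surface.

Given two flows $z$ and $\tilde z$, put
\[
Z=\tilde z-z,\qquad d=\im Z=\tilde y-y,\qquad e=\tilde G-G.
\]
Where $d=0$, we have $e=2(\tilde F-F)$. On the real axis $e=(y+\tilde y)d$, so that
\begin{equation}\label{ends}
e=0\quad\text{at every real zero of }d.
\end{equation}
The functions $d$ and $e$ are harmonic, and they are linked by the identity
\begin{equation}\label{key}
\tilde w-w=-w\tilde w\,Z'.
\end{equation}
In particular, $|\nabla e|=q\tilde q\,|\nabla d|$.

Suppose that $Z$ is not constant, and let $K=\{s>\xi,\ t<0\}$ be a quadrant. Through every zero of $d$ in $K$ there is a piecewise analytic path on which $Z$ is real and strictly monotone; at a critical point of $Z$ there is always a branch along which to continue. We call a maximal such path in $K$ a \emph{nodal path}. It is simple. At each end $Z$ has a finite or infinite limit, and the level sets of $Z$ in $\overline\Pi$ are discrete. Hence each end converges either to infinity or to a point of $\partial K$.

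\begin{lemma}\label{l:mono}
If $-\pi<\theta+\tilde\theta<0$ along a nodal path, then $e$ is strictly monotone along it.
\end{lemma}

\begin{proof}
Let $\sigma$ be a parameter on the path. Since $Z_\sigma$ is real, \eqref{key} gives
\[
e_\sigma=-\im(w\tilde w\,Z_\sigma)=q\tilde q\,\sin(\theta+\tilde\theta)\,Z_\sigma.\qedhere
\]
\end{proof}

We need two standard facts. First, let $V\subset\Pi$ be open, with $d=0$ on $\partial V\cap\Pi$. Then $|d|\mathbf 1_V$ is subharmonic in $\Pi$, and it is $O(|f|^{2/3})$ at infinity. By the Phragm\'en--Lindel\"of principle,
\begin{equation}\label{PL}
|d|\le P\bigl[\,|d|\mathbf 1_{\partial V}\bigr]\quad\text{in }V.
\end{equation}
In particular, if $V$ is non-empty and $d=0$ on all of $\partial V$, then $d\equiv0$.

Second, let $h$ be harmonic near the vertex of $K$, positive in $K$ and zero for $s=\xi$. Then
\begin{equation}\label{edge}
h\text{ is not }O(|f-\xi|^3)\text{ at the vertex.}
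\end{equation}
Indeed, by the Hopf lemma, $h\ge\kappa(s-\xi)|t|$ on a small quarter-circle for some $\kappa>0$. The maximum principle extends this inequality to the quarter-disc.

\subsection{Symmetry}\label{s:symmetry}

We compare $z$ with its reflection $\tilde z(f)=-\overline{z(2\xi-\bar f)}$ in the line $s=\xi$. This is a flow with
\[
\tilde y(s,t)=y(2\xi-s,t),\qquad\tilde G(s,t)=G(2\xi-s,t),\qquad\tilde\theta(s,t)=-\theta(2\xi-s,t).
\]
Denote the corresponding differences by $d_\xi$ and $e_\xi$. Both vanish for $s=\xi$. Let $K_\xi=\{s>\xi,\ t<0\}$.

By \eqref{asym}, we can choose $R_0$ such that $|3fw'/w-1|\le\frac12$ for $|f|\ge R_0$. Put $\rho(\xi)=R_0+3|\xi|$. On a half-circle $f=\xi+\rho e^{-i\alpha}$ with $\rho\ge\rho(\xi)$, we have $|f|\ge R_0$ and $|\xi/f|\le\frac12$. Hence
\[
\theta_\alpha=\re\Bigl[\Bigl(1-\frac\xi f\Bigr)\frac{fw'}w\Bigr]>0.
\]
The reflection takes $\alpha$ to $\pi-\alpha$. Together with \eqref{graph}, this gives
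\begin{equation}\label{sum}
-\pi<\theta+\tilde\theta<0\quad\text{in }K_\xi\cap\{|f-\xi|\ge\rho(\xi)\}.
\end{equation}
We can now prove the maximum principle at infinity.

\begin{lemma}\label{l:infinity}
If $d_\xi>0$ in $K_\xi\cap\{|f-\xi|\le\rho(\xi)\}$, then $d_\xi>0$ in $K_\xi$.
\end{lemma}

\begin{proof}
We drop the index $\xi$. Suppose that $d$ has a zero in $K$, and let $\ell$ be a nodal path through it. The path stays in the region \eqref{sum}, so $e$ is strictly monotone along it. At a finite end of $\ell$ we have $e=0$, either by \eqref{ends} or because $e$ vanishes on the vertical side. Thus at least one end is at infinity.

If the other end is at infinity too, or on the vertical side, then $\ell$ cuts off a subdomain of $K$ with $d=0$ on its whole boundary. This is impossible by \eqref{PL}. So $\ell$ runs from a real point $s_0>\xi$ to infinity, and $|e|$ increases strictly from $0$ along it.

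Let $V$ be the part of $K$ between the vertical side and $\ell$. On $\partial V$, the function $d$ vanishes outside the segment $[\xi,s_0]$. By \eqref{PL}, $|d|\le C/|f|$ in $V$ for large $|f|$. Outside a disc, $|d|\mathbf 1_V$ is subharmonic in the whole plane. Therefore the Caccioppoli inequality gives, for large $R$,
\[
\int_{V\cap\{R<|f-\xi|<2R\}}|\nabla d|^2\le CR^{-2}.
\]
By the Cauchy--Schwarz inequality, there is $\rho\in(R,2R)$ with
\[
\int_{V\cap\{|f-\xi|=\rho\}}|\nabla d|\le CR^{-1}.
\]
Follow this circle from the vertical side, where $e=0$, until it first meets $\ell$. The arc lies in $V$, and on it $|\nabla e|=q\tilde q|\nabla d|\le CR^{2/3}|\nabla d|$. So $|e|\le CR^{-1/3}$ at the point of $\ell$ that we reach. As $R\to\infty$, these points tend to infinity along $\ell$. This contradicts the increase of $|e|$.
\end{proof}

Let $h_\xi=d_\xi/(s-\xi)$, extended by $-2y_s$ to the line $s=\xi$. This function is continuous in $(\xi,f)\in\R\times\overline\Pi$.

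\begin{lemma}\label{l:hopf}
If $d_\xi>0$ in $K_\xi$, then $h_\xi>0$ on $\overline{K_\xi}$.
\end{lemma}

\begin{proof}
On the vertical side, away from the vertex, this is the Hopf lemma. Suppose that $d_\xi=0$ at a real point $s>\xi$. This is a minimum along the axis, so $y=\tilde y$ and $y_s=\tilde y_s$ there. By (b) we get $q=\tilde q$, and then \eqref{rel} and \eqref{graph} give $\theta=\tilde\theta$. Thus $\nabla d_\xi=0$, contrary to the Hopf lemma.

Finally, suppose that $y_s=0$ at the vertex. Then $\theta=0$ there, and $q_s=0$ by \eqref{cube}. Hence $y_{st}=(\cos\theta/q)_s=0$. Since $d_\xi$ is odd in $s-\xi$, it is $O(|f-\xi|^3)$. This contradicts \eqref{edge}.
\end{proof}

\begin{lemma}\label{l:symmetry}
After real translations of $f$ and $z$, we have $z(-\bar f)=-\overline{z(f)}$. Moreover, $-\pi/2<\theta<0$ for $s>0$, $t\le0$, and $\theta_s(0)<0$.
\end{lemma}

\begin{proof}
For the corner $z_0$, the function $y$ is even in $s$, and $y_s<0$ for $s>0$. So its function $h_1$ is positive on the compact set $\overline{K_1}\cap\{|f-1|\le4\}$. We know that $\xi^{-2/3}z(\xi f)\to z_0$ as $\xi\to+\infty$, locally uniformly, and in $C^1$ away from the origin. Hence $h_\xi>0$ on $\overline{K_\xi}\cap\{|f-\xi|\le4\xi\}$ for large $\xi$. Since $\rho(\xi)\le4\xi$ for such $\xi$, Lemma~\ref{l:infinity} gives $d_\xi>0$ in $K_\xi$.

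Let $\xi_0$ be the infimum of those $\xi$ for which $d_{\xi'}>0$ in $K_{\xi'}$ whenever $\xi'\ge\xi$. By Lemma~\ref{l:hopf}, $y_s<0$ for $s>\xi_0$, $t\le0$. On the real axis $y_s>0$ near $-\infty$, so $\xi_0$ is finite. By continuity, $d_{\xi_0}\ge0$ in $K_{\xi_0}$.

Suppose that $d_{\xi_0}\not\equiv0$. Then it is positive in $K_{\xi_0}$, and $h_{\xi_0}>0$ on the closure by Lemma~\ref{l:hopf}. For all $\xi$ near $\xi_0$, continuity gives $h_\xi>0$ on $\overline{K_\xi}\cap\{|f-\xi|\le\rho(\xi)\}$. Then $d_\xi>0$ in $K_\xi$ by Lemma~\ref{l:infinity}, contrary to the definition of $\xi_0$. Thus $d_{\xi_0}\equiv0$.

Translating so that $\xi_0=0$ and $x(0)=0$, we obtain the symmetry. The sign of $y_s$ and \eqref{graph} give the bounds for $\theta$. Lastly, $\theta$ is odd in $s$, and $\theta_t=q^{-3}\sin\theta$ on the real axis by \eqref{rel} and \eqref{cube}. If $\theta_s(0)=0$, then $\theta_{st}(0)=0$ and $\theta=O(|f|^3)$. This contradicts \eqref{edge} for $h=-\theta$, so $\theta_s(0)<0$.
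\end{proof}

\subsection{Uniqueness and existence}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $z$ and $\tilde z$ be two flows with $m=c=\infty$ and no stagnation points. We normalise them as in Lemma~\ref{l:symmetry}, and rescale so that $q(0)=\tilde q(0)=1$. Then $Z=\tilde z-z$ satisfies $Z(0)=Z'(0)=0$.

Suppose that $Z\not\equiv0$. By symmetry, $iZ$ is real on the imaginary axis, so
\[
iZ=b\,(if)^k+O(|f|^{k+1})\quad\text{with }b\in\R\setminus\{0\},\ k\ge2.
\]
Hence a nodal arc of $d=-\re(iZ)$ leaves the origin in the direction $\arg(if)=\pi/(2k)$, which points into the open quadrant $K_0$. Continue this arc to a nodal path $\ell$.

We have $-\pi<\theta+\tilde\theta<0$ throughout $K_0$. By Lemma~\ref{l:mono}, $e$ is strictly monotone along $\ell$, starting from $e(0)=0$. By \eqref{ends}, the other end of $\ell$ cannot lie on the real axis. So it lies on the negative imaginary axis or at infinity. In either case, $\ell$ and its mirror image enclose a subdomain of $\Pi$. Since $d$ is even in $s$, it vanishes on the whole boundary of this subdomain. Now \eqref{PL} gives $d\equiv0$, a contradiction. Thus $z=\tilde z$.

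It remains to show that such a flow exists. Amick and Toland \cite{AT} constructed solitary waves with $m=1$ and bounded Froude numbers, hence bounded $r$, whose crest speeds $a_n$ tend to zero. Rescale them about their crests by \eqref{scaling} with $\lambda=a_n$. By Lemma~\ref{l:compact}, a subsequence converges to a flow with $m=c=\infty$ and $q\ge1$ on the real axis. This flow has no stagnation points, and its normalisation is $z_1$. The stated properties of $z_1$ are contained in Lemmas~\ref{l:corner} and~\ref{l:symmetry}, and flows with a stagnation point were identified in Lemma~\ref{l:corner}.
\end{proof}

\section{Proof of Theorem \ref{thm:crest}}\label{s:crest}

Both assertions are invariant under \eqref{scaling}, so we may assume that $c=1$. By \eqref{cm}, the flux $m$ is then bounded below by an absolute constant. Consider a sequence of such flows $z^n$, and numbers $\lambda_n\to0$ with $q^n(0)\le\lambda_n$. After rescaling about the origin by $\lambda_n$, the fluxes and the reference speeds tend to infinity. By Lemma~\ref{l:compact} and Theorem~\ref{thm:main}, a subsequence of the rescaled flows converges to a translate of one of the flows $z_b$, $b\ge0$.

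\begin{proof}[Proof of (i)]
Suppose that the assertion fails for some $\varepsilon>0$. Then there are flows $z^n$ with $s_*=0$ and $a_n=q^n(0)\to0$, and non-zero points $f_n\to0$ at which one of the two conclusions is false. Take
\[
\lambda_n=\max\bigl(a_n,|f_n|^{1/3}\bigr).
\]
Along a subsequence, $a_n/\lambda_n\to b$ and $f_n/\lambda_n^3\to f_*$, where $\max(b,|f_*|)=1$.

The limit of the rescaled flows has $x(0)=0$ and $q(0)=b$. If $b>0$, the convergence near the origin is smooth, so the limit has $y_s(0)=0$. For each of the flows $z_a$, the origin is the only real point that is stagnant or has $y_s=0$. Hence the limit is $z_b$ itself. The same argument shows that the rescaled comparison flows $z_{a_n/\lambda_n}$ converge to $z_b$.

Since $\max(b,|f_*|)=1$, the point $f_*$ is not a stagnation point of $z_b$. So both sequences converge smoothly near $f_*$, and
\[
w^n(f_n)/w_{a_n}(f_n)\to1.
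\]
Thus \eqref{close} holds at $f_n$ for large $n$.

Now let $f_n$ be real. If $f_*\ne0$, then $f_*\,y_s(f_*)<0$ for $z_b$. If $f_*=0$, then $b=1$; the limit has $y_{ss}(0)<0$, and each approximating flow has $y_s(0)=0$. In both cases, smooth convergence gives $f_n\,y^n_s(f_n)<0$ for large $n$. So both conclusions hold at $f_n$, a contradiction.
\end{proof}

\begin{proof}[Proof of (ii)]
It suffices to find absolute constants $C$ and $\delta_0$ with the following property. If $0<q(s_0)\le\delta_0$, then the surface speed has a local minimum, of value at most $q(s_0)$, within distance $Cq(s_0)^3$ of $s_0$. Indeed, such a minimum is a stagnation point or has $y_s=0$, and we may take $\delta\le\delta_0$.

If no such constants exist, there are flows $z^n$ with $s_0=0$ and $\lambda_n=q^n(0)\to0$ for which the property fails with $C=n$. Rescale by $\lambda_n$ and pass to the limit. The surface speed of the limit tends to infinity in both directions, so it exceeds $2$ at $s=\pm L$ for some $L$. For large $n$, the rescaled speed therefore attains its minimum over $[-L,L]$ at an interior point, and this minimum is at most $1$. This is a contradiction once $n>L$.
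\end{proof}

\end{document}
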